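\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathscr{C}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ot}{\otimes}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\Fgt}{\textup{\textbf{Fgt}}}
\newcommand{\Fg}{\textup{\textbf{Fg}}}
\newcommand{\Db}{\operatorname{D^b}}
\newcommand{\Kb}{\operatorname{K^b}}
\newcommand{\Coh}{\operatorname{H}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
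\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Symmetric tensor categories]{Finitely generated cohomology for symmetric tensor categories in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite symmetric tensor category has finitely generated cohomology, with no restriction on the ground field. This settles the symmetric case of a conjecture of Etingof and Ostrik. It applies in particular to all finite dimensional triangular Hopf algebras, and to all finite group schemes in the higher Verlinde categories. Consequences for Hochschild cohomology, the Rouquier dimension and the representation dimension are also given.
\end{abstract}

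\maketitle

\section{Introduction}

The cohomology ring of a finite tensor category is the Yoneda algebra of its unit object. Etingof and Ostrik conjectured in \cite[Conjecture 2.18]{EO} that this algebra is finitely generated, and that the cohomology of every object is a finitely generated module over it. The theory of support varieties in \cite{BPW} rests on this property. For representations of finite groups, it is the classical theorem of Golod, Venkov and Evens. It was extended to finite group schemes by Friedlander and Suslin \cite{FS}, and to finite supergroup schemes by Drupieski \cite{Dr}.

All of these categories are symmetric. In \cite{Be1}, Bergh showed that finite generation of Hochschild cohomology passes along separable equivalences, and deduced the conjecture for all finite symmetric tensor categories in characteristic zero. His deduction uses Deligne's theorem \cite{De2} to reduce to skew group algebras of exterior algebras. In characteristic $p$ Deligne's theorem fails, as the higher Verlinde categories $\Ver_{p^n}$ of \cite{BEO,Co} show. Coulembier and Flake recently proved a substitute in the preprint \cite{CF}: over an algebraically closed field, every finite symmetric tensor category admits a tensor functor to some $\Ver_{p^n}$. A second proof is announced in \cite{OAI}. Finite generation of cohomology is mentioned in \cite{CF} as a problem that remains.

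In this paper, we solve that problem, and thereby remove the assumption on the characteristic from Bergh's theorem. Our main result, Theorem \ref{thm:main}, is the following.
\begin{center}
\emph{Every finite symmetric tensor category, over any field,\\ has finitely generated cohomology.}
\end{center}
The proof uses the theorem of Coulembier and Flake, together with the known cohomology of the Frobenius kernels of $\GL_N$. It needs no structure theory for group schemes in $\Ver_{p^n}$. The symmetry is essential throughout, and we do not settle the conjecture for non-symmetric categories.

The strategy is to attach to a projective object $X$ of the category $\C$ a monoidal functor $\Theta \colon \Db(\Rep \GL_N) \to \Db(\C)$ which sends the natural module $T$ to $X$. This functor does not preserve the hearts, and $\Theta(T^{(r)})$ typically has cohomology in many degrees. For large $r$, and after removing a finite group, we show that this complex splits into shifts of invertible objects. The reason is that the Friedlander--Suslin classes act on it as Lefschetz operators. Equations for the support variety of $T$ then turn into cohomology classes of $\C$, and since $X$ is projective, the Koszul object of these classes is perfect. Finite generation follows.

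Several ideas come from earlier work. The splitting argument is a divided power variant of Deligne's degeneration criterion \cite{De1}, and the finite group is handled with the norm map of Evens \cite{Ev}. The description of tilting modules for $\GL_N$ through exterior powers is developed in \cite{Do,BEEO}, and alternating powers in tensor categories are studied in \cite{CEO,CFNO}. Closest to Sections \ref{sec:verlinde} and \ref{sec:functor} are \cite{Ne,CFNO}, where symmetric and exterior powers in $\Ver_{p^n}$ are computed from non-tilting modules for algebraic groups, and \cite{CF}, where tensor products with Steinberg modules are analysed over the additive group.

The last section collects some consequences of the main result.

\section{Koszul objects and finite group actions}\label{sec:koszul}

In this section, we record a criterion for finite generation and two reduction steps. Finite tensor categories over a field $k$ are as in \cite{EGNO}. In particular $\End(\unit)=k$, the tensor product is exact, and the projective objects are injective and form a tensor ideal. By a \emph{tensor functor} we mean a $k$-linear exact symmetric monoidal functor; such a functor is faithful. We write $\HH^j(M)$ for the cohomology objects of a complex $M$, and use the K\"unneth formula for these without comment. The cohomology ring of $\C$ is $\Coh^*(\C)=\Ext^*_{\C}(\unit,\unit)$, and its even part is $\Coh^{\ev}(\C)$. The following terminology is that of \cite{Be1}.

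\begin{definition}
We say that $\C$ satisfies \Fgt{} when $\Coh^*(\C)$ is a finitely generated algebra over which all the modules $\Ext^*_{\C}(M,M)$ are finitely generated.
\end{definition}

Since $\Ext^*_{\C}(M,N)\simeq\Ext^*_{\C}(\unit,N\ot M^*)$, it is equivalent to ask that all the modules $\Ext^*_{\C}(\unit,M)$ be finitely generated over some finitely generated subalgebra of $\Coh^{\ev}(\C)$.

From now until Theorem \ref{thm:main}, the field $k$ is algebraically closed of characteristic $p>0$, and $\C$ is a finite symmetric tensor category over $k$. For a class $\eta$ of positive even degree $d$, let $K(\eta)\in\Db(\C)$ be the cone of $\eta\colon\unit[-d]\to\unit$. The \emph{Koszul object} of a sequence of such classes is
$$K(\eta_1,\dots,\eta_t)=K(\eta_1)\ot\cdots\ot K(\eta_t).$$
It comes with a morphism from $\unit$, and it is annihilated by every $\eta_i^2$. The following criterion is well known.

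\begin{lemma}\label{lem:koszul}
If some Koszul object $K(\eta_1,\dots,\eta_t)$ is perfect, then $\C$ satisfies \Fgt.
\end{lemma}

\begin{proof}
For $M\in\C$, put $N_i=\Ext^*_{\C}(\unit,M\ot K(\eta_1,\dots,\eta_i))$. This is a graded module over $k[\eta_1,\dots,\eta_t]$ which is bounded below. The module $N_t$ is finite dimensional, since a perfect complex is a bounded complex of injectives. The triangle defining $K(\eta_i)$ embeds $N_{i-1}/\eta_iN_{i-1}$ into $N_i$. By descending induction and the graded Nakayama lemma, every $N_i$ is finitely generated, including $N_0$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $\V$ be another finite symmetric tensor category. If the Deligne product $\C\boxtimes\V$ satisfies \Fgt, then so does $\C$.
\end{lemma}

\begin{proof}
We have $\Ext^*_{\C\boxtimes\V}(\unit,M\boxtimes\unit)=\Ext^*_{\C}(\unit,M)\ot_k\Coh^*(\V)$, compatibly with products. Now factor out $\Coh^{>0}(\V)$.
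\end{proof}

Suppose next that $\C$ contains $\Rep\Gamma$ as a tensor subcategory, where $\Gamma$ is a finite group of any order. The modules in $\C$ over the separable algebra $k^{\Gamma}$ of functions on $\Gamma$ form a finite symmetric tensor category $\E$, the \emph{de-equivariantization} of $\C$; see \cite[Section 8.23]{EGNO}. The free module functor $R\colon\C\to\E$ is a tensor functor. It preserves projectives, and on $\Rep\Gamma$ it is isomorphic to the forgetful functor to vector spaces. The group $\Gamma$ acts on $\E$ by tensor functors, and $R$ identifies $\C$ with the category of equivariant objects in $\E$. Evens' argument for finite groups applies in this setting.

\begin{proposition}\label{prop:norm}
If $\E$ satisfies \Fgt, then so does $\C$.
\end{proposition}

\begin{proof}
By Noether's theorem on invariants, $\Coh^{\ev}(\E)$ is finite over the subalgebra generated by some homogeneous $\Gamma$-invariant classes $f_1,\dots,f_t$ of positive degree. Let $f$ be one of them, of degree $d$, and represent it by chain maps $\unit\leftarrow Z\to\unit[d]$, the first a quasi-isomorphism. The symmetry makes $\bigotimes_{g\in\Gamma}g(Z)$ into an equivariant complex. Its maps to $\unit$ and to $\unit[d|\Gamma|]$ are equivariant, the latter because $d$ is even. They define a class $\nu(f)\in\Coh^{\ev}(\C)$ with $R(\nu(f))=\prod_g g(f)=f^{|\Gamma|}$.

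For $M\in\C$, consider the Hochschild--Serre spectral sequence
$$E_2^{a,b}=\Coh^a\left(\Gamma,\Ext^b_{\E}(\unit,RM)\right)\Longrightarrow\Ext^{a+b}_{\C}(\unit,M).$$
It is a spectral sequence of modules over $\Coh^{\ev}(\Gamma,k)[z_1,\dots,z_t]$, where $z_i$ acts through $\nu(f_i)$. On the coefficients, $z_i$ acts as $f_i^{|\Gamma|}$, so $\Ext^*_{\E}(\unit,RM)$ is finitely generated over $k[z_1,\dots,z_t]$. By Evens' finiteness theorem \cite{Ev}, the page $E_2$ is a Noetherian module. Hence so are $E_\infty$ and the abutment.
\end{proof}

\section{Frobenius twists and Verlinde categories}\label{sec:verlinde}

We now compute the images of Frobenius twisted $\SL_2$-modules in the derived category of $\Ver_{p^n}$, together with the action of extension classes on them. Our reference for algebraic groups is \cite{Ja}. The Frobenius twist $W^{(r)}$ is the pullback of $W$ along the map raising matrix entries to the power $p^r$, so it has the same underlying space as $W$. Frobenius kernels are written $G_{(r)}$.

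For a reductive group $G$, the functor $\Kb(\Tilt G)\to\Db(\Rep G)$ is a symmetric monoidal triangle equivalence; cf.\ \cite{BBM}. We shall combine this with a standard consequence of the stupid filtration.

\begin{remark}\label{rem:pure}
Let $h$ be a cohomological functor on $\Kb(\Tilt G)$, with $h(Z[j])=0$ for all tilting modules $Z$ and all $j\neq0$. Then, for a complex $Z^\bullet$ of tilting modules, $h(Z^\bullet[j])$ is naturally isomorphic to the $j$th cohomology of the complex obtained by applying $h$ to each term. Thus $h$ is determined by its restriction to $\Tilt G$.
\end{remark}

Put $S=\SL_2$, with upper triangular Borel subgroup $B=U\rtimes\Gm$. Let $E_j$ be the $j$th divided power of the generator $E$ of the Lie algebra of $U$; it raises weights by $2j$. Weight spaces are denoted by $W_\mu$, and $k_\mu$ is the character of weight $\mu$. The simple module and the indecomposable tilting module of highest weight $a$ are $L(a)$ and $\mathsf T(a)$.

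Fix $n\ge1$, and put $q=p^{n-1}$ and $\St=L(q-1)=\mathsf T(q-1)$. By \cite{BEO,Co}, the category $\V=\Ver_{p^n}$ is a finite symmetric tensor category, equipped with a symmetric monoidal functor $\Sigma\colon\Tilt S\to\V$. This functor is full, and it kills precisely the morphisms that factor through a sum of modules $\mathsf T(a)$ with $a\ge p^n-1$. The indecomposable projectives of $\V$ are the objects $\Sigma\mathsf T(a)$ with $q-1\le a\le p^n-2$. Applying $\Sigma$ termwise gives a symmetric monoidal triangle functor
$$\Psi\colon\Db(\Rep S)\simeq\Kb(\Tilt S)\longrightarrow\Db(\V).$$

The functor $Z\mapsto\St\ot Z^{(n-1)}$ identifies $\Rep S$ with a sum of its own blocks, the Steinberg component, and it sends $\mathsf T(a)$ to $\mathsf T(q-1+qa)$; see \cite[II.10.5 and II.E.9]{Ja}. For $0\le w\le p-2$, put
$$P_w=\Sigma\left(\St\ot L(w)^{(n-1)}\right),\qquad P=P_0.$$
These objects are projective, with $\End(P_w)=k$ and no nonzero morphisms between different ones.

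For an $S$-module $M$, write the Steinberg component of $\St\ot M$ as $\St\ot(M^\flat)^{(n-1)}$. If $M$ is tilting, then so is $M^\flat$. Over $S_{(n-1)}$, the module $\St$ is the baby Verma module of highest weight $q-1$. Therefore, as $B$-modules,
$$(M^\flat)^{(n-1)}=\Hom_{S_{(n-1)}}(\St,\St\ot M)=\Hom_{B_{(n-1)}}(k_{q-1},\St\ot M).$$
The last expression makes sense for every module $M$ over the group $\widehat U=U_{(n)}\rtimes\Gm$, and it is exact in $M$ because $\St$ is projective over $B_{(n-1)}$. In this way $M\mapsto M^\flat$ becomes an exact functor from $\widehat U$-modules to $(U_{(1)}\rtimes\Gm)$-modules, that is, to graded $k[E]/(E^p)$-modules. It satisfies $(Z^{(n-1)})^\flat=Z$.

For a graded $k[E]/(E^p)$-module $Z$, let $t_w(Z)$ be the bounded complex
$$\cdots\longrightarrow Z_{w+2-2p}\xrightarrow{E^{p-1}}Z_w\xrightarrow{\ E\ }Z_{w+2}\xrightarrow{E^{p-1}}Z_{w+2p}\longrightarrow\cdots$$
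with $Z_w$ in degree zero. It is acyclic when $Z$ is free. The functor $t_w$ is exact, and so it extends to the bounded derived category.

\begin{lemma}\label{lem:tate}
For $0\le w\le p-2$ and $M\in\Db(\Rep S)$, there are natural isomorphisms
$$\Hom_{\V}\left(P_w,P\ot\HH^j\Psi(M)\right)\simeq\Coh^j t_w(M^\flat).$$
\end{lemma}

\begin{proof}
By Remark \ref{rem:pure}, it suffices to treat tilting modules $M$. The left side then vanishes for $j\ne0$. For $j=0$, it is $\Hom_S(L(w),M^\flat)$ modulo the morphisms that factor through sums of modules $\mathsf T(a)$ with $a\ge p-1$. Evaluation at a highest weight vector maps $\Hom_S(L(w),Z)$ naturally to $\Coh^0t_w(Z)$, and we examine this map for $Z=\mathsf T(a)$.

If $a\ge p-1$, then $Z$ is free over $k[E]/(E^p)$, and $t_w(Z)$ is acyclic. If $a\le p-2$, then $Z=L(a)$, and $t_w(Z)$ reduces to the map $E\colon Z_w\to Z_{w+2}$. This map is surjective. Its kernel is the highest weight line if $a=w$, and zero otherwise.
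\end{proof}

Recall from \cite[I.4.27]{Ja} that for odd $p$,
$$\Coh^*(U_{(n)},k)=k[x_1,\dots,x_n]\ot\Lambda(\lambda_1,\dots,\lambda_n).$$
Here $x_i$ has degree $2$ and weight $-2p^i$, while $\lambda_i$ has degree $1$ and weight $-2p^{i-1}$. For $p=2$, the ring is $k[\lambda_1,\dots,\lambda_n]$, and we put $x_i=\lambda_i^2$. Pullback along the Frobenius map raises all indices by one. Coefficients will always be taken with respect to the monomial basis.

Define $\psi=\Psi(L(p-2)^{(n-1)})$. We write $\psi^j$ for $\unit$ when $j$ is even, and for $\psi$ when $j$ is odd.

\begin{proposition}\label{prop:twist}
\emph{(1)} We have $\Psi(L(p-1)^{(n-1)})=0$. Moreover, $\psi$ is an object of $\V$ with $\psi\ot\psi\simeq\unit$, and the symmetry of $\psi\ot\psi$ is $-1$. If $p=2$, then $\psi=\unit$.

\emph{(2)} For $W\in\Rep S$, there are isomorphisms $\HH^j\Psi(W^{(n)})\simeq\psi^j\ot W_j$, natural in $W$.

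\emph{(3)} These isomorphisms can be chosen so that the following holds. Take $e\in\Ext^d_S(W^{(n)},W^{(n)})$ with $d$ even, and let $\bar e\in\End_k(W)$ be the coefficient of $x_n^{d/2}$ in the restriction of $e$ to $U_{(n)}$. Then the map $\HH^j\Psi(W^{(n)})\to\HH^{j+d}\Psi(W^{(n)})$ induced by $e$ is $1\ot\bar e$.
\end{proposition}

\begin{proof}
(1) The functor $P\ot-$ is exact and faithful, and
$$P\ot\Psi(\mathsf T(a)^{(n-1)})=\Sigma\mathsf T(q-1+qa).$$
Hence $\Psi(\mathsf T(a)^{(n-1)})$ lies in $\V$, and it vanishes for $a\ge p-1$. Now $L(p-2)\ot L(p-2)$ is the sum of $k$ and modules $\mathsf T(a)$ with $a\ge p-1$. For odd $p$, the summand $k$ corresponds to an alternating form. This proves (1).

(2) Represent $W^{(1)}$ by a complex $Z^\bullet$ of tilting modules. Then $P\ot\Psi(W^{(n)})$ is the complex $\Sigma(\St\ot(Z^\bullet)^{(n-1)})$, whose terms are sums of the objects $P_w$. By Lemma \ref{lem:tate},
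$$P\ot\HH^j\Psi(W^{(n)})\simeq\bigoplus_{w=0}^{p-2}P_w\ot\Coh^jt_w(W^{(1)}).$$
As $E$ acts as zero on $W^{(1)}$, the complexes on the right have zero differential. It follows that $W\mapsto\HH^j\Psi(W^{(n)})$ is an exact functor.

The module $L(1)^{(1)}=L(p)$ is quasi-isomorphic to the complex
$$L(p-2)\longrightarrow\mathsf T(p)\longrightarrow L(p-2)$$
in degrees $-1,0,1$. Hence the cohomology of $\Psi(L(1)^{(n)})$ consists of one copy of $\psi$ in each of the degrees $\pm1$. Every $W$ is a subquotient of a sum of tensor powers of $L(1)$. By exactness, $\HH^j\Psi(W^{(n)})$ is therefore a direct sum of copies of $\psi^j$.

Put $w(j)=0$ for even $j$ and $w(j)=p-2$ for odd $j$, so that $P\ot\psi^j=P_{w(j)}$. For $M\in\Db(\Rep\widehat U)$, put $\tau^j(M)=\Coh^jt_{w(j)}(M^\flat)$. Lemma \ref{lem:tate} gives
$$\Hom_{\V}\left(\psi^j,\HH^j\Psi(W^{(n)})\right)\simeq\tau^j(W^{(n)}),$$
naturally for all morphisms in the derived category. Over $\widehat U$, we have $W^{(n)}=\bigoplus_\mu W_\mu\ot k_{p^n\mu}$. The term of degree $j$ in $t_{w(j)}$ is the weight space of weight $pj$. Thus $\tau^j(k_{p^n\mu})$ is one dimensional if $\mu=j$, and zero otherwise. Choosing a basis vector in each $\tau^j(k_{p^nj})$ proves (2).

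(3) The class $x_n\colon k_{p^nj}\to k_{p^n(j+2)}[2]$ is inflated from $U_{(1)}\rtimes\Gm$. There it is represented by an extension of length two whose middle terms are free over $k[E]/(E^p)$. It therefore induces an isomorphism $\tau^j(k_{p^nj})\to\tau^{j+2}(k_{p^n(j+2)})$. Choose the basis vectors so that they correspond under these isomorphisms.

The restriction of $e$ to $\widehat U$ is a matrix of morphisms $k_{p^n\mu}\to k_{p^n\nu}[d]$. Only the entries with $\mu=j$ and $\nu=j+d$ contribute to $\tau^j(e)$. These are elements of $\Coh^d(U_{(n)},k)$ of weight $-p^nd$. The list of weights above shows that every such element is a multiple of $x_n^{d/2}$, and (3) follows.
\end{proof}

\section{Exterior powers and general linear groups}\label{sec:functor}

In this section, we construct the functor $\Theta$. The starting point is the following result.

\begin{theorem}[{\cite[Theorem B]{CF}}]\label{thm:fibre}
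Every finite symmetric tensor category over an algebraically closed field of characteristic $p>0$ admits a tensor functor to $\Ver_{p^n}$ for some $n\ge1$.
\end{theorem}

Choose such a functor $F\colon\C\to\V=\Ver_{p^n}$. It extends to $\C\boxtimes\V$ by $M\boxtimes N\mapsto F(M)\ot N$. In view of Lemma \ref{lem:product}, we may and do replace $\C$ by $\C\boxtimes\V$. Thus $\C$ contains $\V$, and $F$ is the identity on $\V$.

Let $X$ be the tensor product of $P$ and a nonzero projective object of $\C$. Both $X$ and $F(X)$ are then nonzero and projective. Fix an isomorphism $F(X)\simeq\Sigma(T)$, where $T$ is a sum of modules $\mathsf T(a)$ with $q-1\le a\le p^n-2$. Choose a basis of weight vectors in which $T$ is defined over $\mathbb F_p$, and put $G=\GL(T)=\GL_N$. The homomorphism $S\to G$ commutes with the Frobenius maps. Define
$$\Phi\colon\Db(\Rep G)\longrightarrow\Db(\V),\qquad\Phi(M)=\Psi(M|_S).$$
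The exterior powers of $T$ need not be tilting modules for $S$. Nevertheless, we shall see that $\Phi$ sends them into $\V$.

\begin{lemma}\label{lem:boundtwist}
For $r\ge1$, we have $\HH^j\Phi(T^{(r)})=0$ for $j<2-p^r$.
\end{lemma}

\begin{proof}
If $r\ge n$, this follows from Proposition \ref{prop:twist}(2), since the weights of $T^{(r-n)}$ are at least $-p^{r-n}(p^n-2)\ge2-p^r$. Suppose that $1\le r<n$. The $S$-module $T$ is a direct summand of $\St\ot T'$ for some $T'$, and
$$\St^{(r)}=L(p-1)^{(r)}\ot\cdots\ot L(p-1)^{(r+n-2)}$$
has $L(p-1)^{(n-1)}$ among its factors. Hence $\Phi(T^{(r)})=0$ by Proposition \ref{prop:twist}(1).
\end{proof}

\begin{lemma}\label{lem:bound}
If $M$ is a polynomial $G$-module which is homogeneous of degree $d\ge2$, then $\HH^j\Phi(M)=0$ for $j<2-d$.
\end{lemma}

\begin{proof}
We use induction on $d$. Since $\Phi(T)\in\V$, the induction hypothesis shows that $\Phi(\Sym^aT)$ has no cohomology in degrees below $1-a$, for all $1\le a<d$.

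Let $m$ be the least degree in which $\Phi(M)$ has cohomology, as $M$ runs through all polynomial modules of degree $d$. There are only finitely many simple such modules, so $m$ exists and is attained by a simple module $L$. If $L$ embeds into a polynomial module $M$ of degree $d$, then $\HH^{m-1}\Phi(M/L)=0$, and hence $\HH^m\Phi(M)\neq0$.

Now $L$ embeds into some $\Sym^{d_1}T\ot\cdots\ot\Sym^{d_t}T$, where the $d_i$ are positive with sum $d$. If $t\ge2$, we obtain $m\ge t-d\ge2-d$. If $t=1$ and $d$ is not a power of $p$, choose $0<a<d$ with $\binom da\ne0$ in $k$. Then $\Sym^dT$ embeds into $\Sym^aT\ot\Sym^{d-a}T$, and we are back in the first case. Finally, if $t=1$ and $d=p^r$, then $L$ is the socle $T^{(r)}$ of $\Sym^dT$, and Lemma \ref{lem:boundtwist} applies.
\end{proof}

\begin{proposition}\label{prop:exterior}
For all $d$, the complex $\Phi(\Lambda^dT)$ lies in $\V$. Moreover, $\Phi$ sends the canonical maps $T^{\ot d}\to\Lambda^dT$ and $\Lambda^dT\to T^{\ot d}$ to an epimorphism and a monomorphism, respectively.
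\end{proposition}

\begin{proof}
We use induction, the cases $d\le1$ being clear. Let $C^\bullet$ be the part of polynomial degree $d$ in the cobar complex of the exterior coalgebra:
$$C^0=\Lambda^dT\longrightarrow C^1=\bigoplus_{0<a<d}\Lambda^aT\ot\Lambda^{d-a}T\longrightarrow\cdots\longrightarrow C^{d-1}=T^{\ot d}.$$
Exterior algebras are Koszul, so the only cohomology of $C^\bullet$ is $\Sym^dT$ in degree $d-1$. By Lemma \ref{lem:bound}, we have $\HH^j\Phi(C^\bullet)=0$ for $j\le0$.

By induction, $\Phi(C^i)\in\V$ for $i\ge1$. Hence the subcomplex $C^{\ge1}$ satisfies $\HH^j\Phi(C^{\ge1})=0$ for $j\le0$, and $\HH^1\Phi(C^{\ge1})$ embeds into $\Phi(C^1)$. The triangle $C^{\ge1}\to C^\bullet\to C^0$ now shows that $\Phi(\Lambda^dT)$ has no cohomology in negative degrees, and that $\HH^0\Phi(\Lambda^dT)$ embeds into $\Phi(C^1)$. By induction again, each $\Phi(\Lambda^aT\ot\Lambda^{d-a}T)$ embeds into $\Phi(T^{\ot d})$. The composite maps $\Lambda^dT\to T^{\ot d}$ all equal the canonical one up to sign. Therefore $\HH^0\Phi(\Lambda^dT)\to\Phi(T^{\ot d})$ is a monomorphism.

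The remaining assertions are dual to these, since $T$ is a selfdual $S$-module and $\Psi$ commutes with taking duals.
\end{proof}

This allows us to lift $\Phi$ from $\V$ to $\C$.

\begin{theorem}\label{thm:theta}
There is a $k$-linear symmetric monoidal triangle functor
$$\Theta\colon\Db(\Rep G)\longrightarrow\Db(\C)$$
with $\Theta(T)=X$, together with natural isomorphisms $F(\HH^j\Theta(M))\simeq\HH^j\Phi(M)$.
\end{theorem}

\begin{proof}
By a \emph{word} we mean a tensor product of modules $\Lambda^dT$ and $\det^{-1}$. The tilting modules for $G$ are the direct summands of sums of words \cite{Do}. By Proposition \ref{prop:exterior}, the functor $\Phi$ restricts to a symmetric monoidal functor $\Tilt G\to\V$.

Let $A^d\in\C$ be the image of the antisymmetrizer $\sum_{\sigma\in\mathfrak S_d}\operatorname{sgn}(\sigma)\sigma$ on $X^{\ot d}$. On $T^{\ot d}$, the antisymmetrizer is the composite of the two canonical maps through $\Lambda^dT$. Proposition \ref{prop:exterior} thus identifies $F(A^d)$ with $\Phi(\Lambda^dT)$, compatibly with the maps to and from $F(X)^{\ot d}$. In particular, $A^N$ is invertible, because $F(A^N)$ is. For a word $M$, let $\Theta(M)$ be the corresponding tensor product of the objects $A^d$ and $(A^N)^*$. We obtain identifications $F\Theta(M)=\Phi(M)$ which respect tensor products.

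We claim that for every morphism $f\colon M\to M'$ between words, $\Phi(f)$ is the image under $F$ of a morphism $\Theta(M)\to\Theta(M')$. After tensoring with a power of the determinant, we may assume that $\det^{-1}$ does not occur. We may also assume that $M$ and $M'$ have the same degree $d$, since otherwise $f=0$. Let $\pi\colon T^{\ot d}\to M$ and $\iota\colon M'\to T^{\ot d}$ be the canonical maps. The map $k\mathfrak S_d\to\End_G(T^{\ot d})$ is surjective \cite{DP}, so $\iota f\pi$ is given by some $b\in k\mathfrak S_d$. This element also acts on $X^{\ot d}$, and $F$ sends that action to $\Phi(\iota)\Phi(f)\Phi(\pi)$. As $F$ is exact and faithful, the action factors as
$$X^{\ot d}\twoheadrightarrow\Theta(M)\longrightarrow\Theta(M')\hookrightarrow X^{\ot d},$$
and the middle map lifts $\Phi(f)$. This proves the claim.

Since $F$ is faithful, the lifts are unique. They therefore respect sums, composition, tensor products and the symmetry. Passing to sums and summands gives a symmetric monoidal functor $\Theta\colon\Tilt G\to\C$ with $F\Theta\simeq\Phi$, and we apply it termwise to $\Kb(\Tilt G)$. The isomorphisms on cohomology follow from Remark \ref{rem:pure} with $h=\HH^0\Phi$.
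\end{proof}

\section{A splitting theorem}\label{sec:splitting}

We next study the complexes $\Theta(W^{(r)})$ for large $r$, beginning with their cohomology objects. Note that $\psi\in\V\subseteq\C$.

\begin{lemma}\label{lem:gamma}
For $r\ge n$, the functors $W\mapsto\HH^j\Theta(W^{(r)})$ on $\Rep G$ are exact. Furthermore, there are an integer $r\ge n$ and a tensor subcategory $\Rep\Gamma\subseteq\C$, with $\Gamma$ a finite group and with $F$ as the forgetful functor, such that
$$\psi^j\ot\HH^j\Theta(W^{(r)})\in\Rep\Gamma$$
for all $j$ and all $W\in\Rep G$.
\end{lemma}

\begin{proof}
Exactness may be checked after applying $F$, and then it follows from Theorem \ref{thm:theta} and Proposition \ref{prop:twist}(2).

The objects of $\C$ which $F$ sends to sums of copies of $\unit$ form a tensor subcategory. It is finite, and $F$ is a fibre functor on it, so it equals $\Rep\Pi$ for a finite group scheme $\Pi$. By Proposition \ref{prop:twist}(2), the formula
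$$\omega(W)=\bigoplus_j\psi^j\ot\HH^j\Theta(W^{(n)})$$
defines an exact functor $\Rep G\to\Rep\Pi$. It is symmetric monoidal, because the signs in the K\"unneth formula cancel against the symmetry of $\psi$. By Tannaka duality, $\omega$ is isomorphic to restriction along a homomorphism $\Pi\to G$. The identity component $\Pi^\circ$ is infinitesimal, so it maps into $G_{(s)}$ for some $s$. It then acts trivially on $\omega(W^{(s)})$. Take $r=n+s$ and $\Gamma=\Pi/\Pi^\circ$.
\end{proof}

Fix $r$ and $\Gamma$ as in the lemma. Let $R\colon\C\to\E$ be the de-equivariantization, put $\Theta'=R\Theta$, and write $\psi$ also for $R(\psi)$. On $\Rep\Gamma$, both $R$ and $F$ are the forgetful functor. Hence $\HH^j\Theta'(W^{(r)})$ is a sum of copies of $\psi^j$, and its multiplicity space is that of $\HH^j\Phi(W^{(r)})$, naturally for morphisms in $\Db(\Rep G)$. In particular,
\begin{equation}\label{eq:cohomology}
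\HH^j\Theta'(T^{(r)})\simeq\psi^j\ot M_j,\qquad\text{where } M_j=(T^{(r-n)})_j.
\end{equation}
Thus $\bigoplus_jM_j$ is the vector space $T$, with its weights multiplied by $p^{r-n}$.

Friedlander and Suslin constructed universal classes $e_i\in\Ext_G^{2p^{i-1}}(T^{(i)},T^{(i)})$ in \cite{FS}. For $0\le l<r$, let
$$\varepsilon_l=e_{l+1}^{(r-l-1)}\in\Ext_G^{2p^l}(T^{(r)},T^{(r)}).$$
The group $G_{(r)}$ acts trivially on $T^{(r)}$, so the restriction of $\varepsilon_l$ to it is a matrix with entries in $\Coh^{2p^l}(G_{(r)},k)$. We need two facts about these classes. The finiteness in (1) below is \cite[Theorem 1.5]{FS}, and (2) is \cite[Theorem 5.2]{SFB1}. The injectivity in (1) follows from (2) and \cite[Theorem 5.2]{SFB2}, which identifies the points of the spectrum with the homomorphisms $\exp_\alpha$.

\begin{theorem}[Friedlander--Suslin, Suslin--Friedlander--Bendel]\label{thm:SFB}
\emph{(1)} The algebra $\Coh^{\ev}(G_{(r)},k)$ is finite over the subalgebra $A$ generated by the entries of $\varepsilon_0,\dots,\varepsilon_{r-1}$, and the induced map of maximal ideal spectra is injective.

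\emph{(2)} Let $\alpha_0,\dots,\alpha_{r-1}$ be commuting matrices with $\alpha_i^p=0$, and define $\exp_\alpha\colon\mathbb G_{a(r)}\to G$ by $s\mapsto\prod_i\exp(s^{p^i}\alpha_i)$. With a suitable scaling of the classes, the coefficient of $x_r^{p^l}$ in $\exp_\alpha^*(\varepsilon_l)$ is the matrix obtained by raising the entries of $\alpha_l$ to the power $p^r$.
\end{theorem}

The next lemma plays the role of the hard Lefschetz theorem.

\begin{lemma}\label{lem:lefschetz}
A homogeneous endomorphism of $\bigoplus_jM_j$ of negative degree is zero if it commutes with the operators induced by $\varepsilon_0,\dots,\varepsilon_{r-1}$.
\end{lemma}

\begin{proof}
An element $s$ of $U_{(n)}$ acts on $T$ as
$$\sum_{j<p^n}s^jE_j=\prod_{i<n}\exp(s^{p^i}E_{p^i}).$$
Compose $U_{(n)}\to G$ with the map $\mathbb G_{a(r)}\to U_{(n)}$ given by $s\mapsto s^{p^{r-n}}$. The result is $\exp_\alpha$, where $\alpha_l=0$ for $l<r-n$, and $\alpha_{r-n+i}=E_{p^i}$ for $0\le i<n$. Pullback along this map sends $x_n$ to $x_r$, and distinct monomials to distinct monomials. Moreover, the matrices $E_{p^i}$ have entries in $\mathbb F_p$. By Theorem \ref{thm:SFB}(2) and Proposition \ref{prop:twist}(3), the class $\varepsilon_{r-n+i}$ therefore acts on $\bigoplus_jM_j=T$ as $E_{p^i}$.

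The weights of $T$ have absolute value at most $p^n-2$, so $E_j$ acts as zero for $j\ge p^n$. An endomorphism which commutes with the $E_{p^i}$ for $i<n$ thus commutes with all the $E_j$, and is a $U$-invariant vector in the $S$-module $\End_k(T)$. A nonzero $U$-invariant weight vector in a finite dimensional $S$-module has nonnegative weight.
\end{proof}

We call a complex $Y$ \emph{split} if it is isomorphic to $\bigoplus_j\HH^j(Y)[-j]$ in the derived category.

\begin{theorem}\label{thm:split}
The complex $\Theta'(W^{(r)})$ is split for every $W\in\Rep G$.
\end{theorem}

\begin{proof}
Consider first $Y=\Theta'(T^{(r)})$. For $a=0,1$, there are spectral sequences
$$E_2^{i,j}=\Ext^i_{\E}(\psi^a,\HH^jY)\Longrightarrow\Hom_{\Db(\E)}(\psi^a,Y[i+j]).$$
They are natural in $Y$, and compatible with composition by elements of $\Ext^*_{\E}(\psi^b,\psi^a)$. Let $s\ge2$, and suppose that all differentials before $d_s$ vanish in both of them. By \eqref{eq:cohomology}, the two $E_2$-pages are generated under composition by the spaces $\Hom(\psi^j,\HH^jY)=M_j$. Hence $d_s$ is determined by its restrictions
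$$\delta_j\colon M_j\longrightarrow M_{j-s+1}\ot\Ext^s_{\E}(\psi^j,\psi^{j-s+1}).$$
The extension group depends only on the parity of $j$. Fix a parity, and a linear form $\chi$ on the corresponding group. Take the maps $(1\ot\chi)\delta_j$ for the $j$ of this parity, and zero for the other $j$. Together they form an endomorphism of $\bigoplus_jM_j$ of degree $1-s<0$. The morphisms $\Theta'(\varepsilon_l)$ have even degree, so by naturality this endomorphism commutes with the operators that they induce. It is zero by Lemma \ref{lem:lefschetz}, and thus $d_s=0$.

The spectral sequences degenerate, so every morphism $\psi^j\to\HH^jY$ lifts to a morphism $\psi^j[-j]\to Y$. Lifting a basis of each $M_j$ shows that $Y$ is split.

The modules $W$ for which $\Theta'(W^{(r)})$ is split are closed under direct sums, tensor products and duals. They are also closed under quotients. Indeed, by Lemma \ref{lem:gamma}, a surjection $W\to W'$ induces epimorphisms $\HH^j\Theta'(W^{(r)})\to\HH^j\Theta'(W'^{(r)})$. These have sections, since the objects are semisimple. Composing the sections with a splitting of $\Theta'(W^{(r)})$ and the map to $\Theta'(W'^{(r)})$ splits the latter complex. Closure under submodules follows by duality. Finally, every $G$-module is obtained from $T$ by these operations.
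\end{proof}

\begin{corollary}\label{cor:kill}
If a morphism $f$ in $\Db(\Rep G)$ becomes zero in $\Db(\Rep G_{(r)})$, then $\Theta'(f)=0$.
\end{corollary}

\begin{proof}
Write $f\colon M\to M'$. Induction from $G_{(r)}$ to $G$ is exact, and it sends $M'$ to $M'\ot k[G/G_{(r)}]=M'\ot k[G]^{(r)}$. By Shapiro's lemma, the composite
$$M\xrightarrow{\ f\ }M'\longrightarrow M'\ot k[G]^{(r)}$$
is zero. Rational cohomology commutes with directed unions, so the same holds with $k[G]$ replaced by some finite dimensional submodule $W$ containing the constants. It therefore suffices to show that $\unit\to\Theta'(W^{(r)})$ is a split monomorphism. By Lemma \ref{lem:gamma}, this morphism embeds $\unit$ into the semisimple object $\HH^0\Theta'(W^{(r)})$. By Theorem \ref{thm:split}, a retraction of this embedding extends to the whole complex.
\end{proof}

\section{Finitely generated cohomology}\label{sec:main}

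It remains to produce cohomology classes. Let $\mathfrak a$ be the kernel of the map
$$-\ot T\colon\Coh^{\ev}(G_{(r)},k)\longrightarrow\Ext^*_{G_{(r)}}(T,T).$$
Its zero set in the maximal ideal spectrum is the support variety of $T$. We first cut out this variety by a morphism which is defined over all of $G$.

\begin{lemma}\label{lem:equations}
There is a morphism
$$c\colon\bigoplus_dW_d^{(r)}[-d]\longrightarrow k$$
in $\Db(\Rep G)$, where the $W_d$ are $G$-modules and $d$ runs through finitely many positive even integers, with the following property. The restriction of $c$ to $G_{(r)}$ is a list of classes in $\mathfrak a$ whose common zero set is the support variety of $T$.
\end{lemma}

\begin{proof}
Let $Q_d$ be the part of degree $d$ in the tensor algebra on $r$ copies of $\End_k(T)^*$, placed in the degrees $2p^l$ for $0\le l<r$. View $\varepsilon_l$ as a morphism $\End_k(T)^{*(r)}[-2p^l]\to k$. Tensor products of these give morphisms $Q_d^{(r)}[-d]\to k$ in $\Db(\Rep G)$. On $G_{(r)}$, such a morphism amounts to a $G$-linear map $Q_d^{(r)}\to\Coh^d(G_{(r)},k)$. Its image is the part of degree $d$ in the algebra $A$ from Theorem \ref{thm:SFB}.

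The ideal $\mathfrak a$ is $G$-stable, so its preimage in $Q_d^{(r)}$ is $W_d^{(r)}$ for a submodule $W_d\subseteq Q_d$. Let $c$ be the sum of the restrictions to these submodules, taken over the degrees of a finite homogeneous generating set for the ideal $A\cap\mathfrak a$. Since $\Coh^{\ev}(G_{(r)},k)$ is finite over $A$, the zero set of $A\cap\mathfrak a$ in the spectrum of $A$ is the image of the support variety of $T$. The map of spectra is injective, so the preimage of this zero set is the support variety itself.
\end{proof}

Complete the coevaluation of $T$ to a triangle
$$J\xrightarrow{\ \iota\ }k\longrightarrow T\ot T^*\longrightarrow J[1]$$
in $\Db(\Rep G)$. Note that $\iota\ot T=0$, since $T\to T\ot T^*\ot T$ is a split monomorphism.

\begin{lemma}\label{lem:nilpotent}
Let $m\ge1$, and let $\xi\colon k\to Z$ be the canonical map to the cone of $c^{\ot m}$. Then $\Theta'(\xi^{\ot s}\circ\iota^{\ot t})=0$ for some $s,t\ge0$.
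\end{lemma}

\begin{proof}
By Corollary \ref{cor:kill}, we may work in $\Db(\Rep G_{(r)})$. There $c^{\ot m}$ is a list of classes $\theta_1,\dots,\theta_s$, whose common zero set is again the support variety of $T$. Since $\xi\theta_i=0$, the morphism $\xi$ factors through each $k\to K(\theta_i)$. Hence $\xi^{\ot s}$ factors through the canonical morphism $\kappa\colon k\to K_0$, where $K_0=K(\theta_1,\dots,\theta_s)$.

The support variety of $K_0$ is contained in that of $T$. Thick tensor ideals in the stable category of a finite group scheme are determined by supports \cite{FP,BIKP}. Moreover, the thick tensor ideal of $\Db(\Rep G_{(r)})$ generated by $T$ contains all perfect complexes. It therefore contains $K_0$.

The objects $M$ such that $\iota^{\ot t}\ot M=0$ for some $t$ form a thick tensor ideal \cite[Proposition 2.12]{Ba}, and this ideal contains $T$. Thus $\iota^{\ot t}\ot K_0=0$ for some $t$, and then
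$$\kappa\circ\iota^{\ot t}=(\iota^{\ot t}\ot K_0)\circ(J^{\ot t}\ot\kappa)=0.\qedhere$$
\end{proof}

We have arrived at the main result.

\begin{theorem}\label{thm:main}
Let $k$ be any field, and $\C$ a finite symmetric tensor category over $k$. Then $\C$ satisfies \Fgt.
\end{theorem}

\begin{proof}
In characteristic zero, this is \cite[Theorem 4.3]{Be1}. The condition \Fgt{} is unaffected by extension of scalars \cite[Section 5.1 and Lemma 5.2]{NP}, so we may assume that $k$ is algebraically closed of characteristic $p>0$. We are then in the setting of the preceding sections. By Lemma \ref{lem:product}, Proposition \ref{prop:norm} and Lemma \ref{lem:koszul}, it suffices to find a perfect Koszul object in $\Db(\E)$.

By Theorem \ref{thm:split}, the source of $\Theta'(c)$ is a finite direct sum of shifts of $\unit$ and $\psi$. Thus $\Theta'(c)$ is a list of morphisms
$$\zeta_i\colon\psi^{a_i}[-n_i]\longrightarrow\unit,\qquad n_i\in\mathbb Z.$$
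If $n_i<0$, then $\zeta_i=0$. The same holds if $n_i=0$. Indeed, $c\ot T$ vanishes on $G_{(r)}$, so $\zeta_i\ot RX=0$ by Corollary \ref{cor:kill}, and tensoring with the nonzero object $RX$ is faithful on $\E$. Let $\zeta_1,\dots,\zeta_u$ be the nonzero members of the list, and put
$$\eta_i=\zeta_i\ot\zeta_i\in\Coh^{2n_i}(\E),\qquad K=K(\eta_1,\dots,\eta_u),$$
with $K=\unit$ if $u=0$. The classes $\eta_i$ have positive even degrees. We show that $K$ is perfect.

Since $\eta_i^2$ annihilates $K$, we have $\zeta_i^{\ot4}\ot K=0$. Put $m=3u+1$. Every nonzero component of $\Theta'(c)^{\ot m}$ contains some $\zeta_i$ at least four times, and so $\Theta'(c^{\ot m})\ot K=0$. Take $\xi$, $s$ and $t$ as in Lemma \ref{lem:nilpotent} for this $m$. Then $\Theta'(\xi)\ot K$ is a split monomorphism, and hence so is $\Theta'(\xi)^{\ot s}\ot K$. The lemma now shows that the morphism
$$\Theta'(\iota)^{\ot t}\ot K\colon\Theta'(J)^{\ot t}\ot K\longrightarrow K$$
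is zero. Consequently, $K$ is a direct summand of its cone.

On the other hand, the cone of $\Theta'(\iota)$ is $RX\ot RX^*$, which is projective. The perfect complexes form a thick tensor ideal, so by the octahedral axiom the cone of $\Theta'(\iota)^{\ot t}\ot K$ is perfect. Therefore $K$ is perfect.
\end{proof}

\section{Some further applications}

We close with some consequences of Theorem \ref{thm:main}. The modules over a finite dimensional triangular Hopf algebra form a finite symmetric tensor category. So do the representations of a finite group scheme in a finite symmetric tensor category. This gives the following.

\begin{corollary}
\emph{(1)} If $H$ is a finite dimensional triangular Hopf algebra over a field $k$, then $\Coh^*(H,k)$ is finitely generated, and $\Coh^*(H,M)$ is a finitely generated module over it for every finite dimensional $H$-module $M$.

\emph{(2)} For all primes $p$ and all $n\ge1$, the category $\Ver_{p^n}$ satisfies \Fgt, and so does the category of representations of every finite group scheme in $\Ver_{p^n}$.
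\end{corollary}

An explicit description of $\Coh^*(\Ver_{p^n})$ is conjectured in \cite{BE}; we do not determine this ring.

Next, a finite dimensional algebra $A$ is said to satisfy \Fg{} when its Hochschild cohomology ring is Noetherian and every $\Ext_A^*(M,M)$, with $M$ finite dimensional, is finitely generated over that ring. An algebra $A'$ \emph{separably divides} $A$ when $A'$ is a bimodule summand of $V\ot_AV'$, for some finite dimensional bimodules ${}_{A'}V_A$ and ${}_AV'_{A'}$ which are projective on each side. Combined with Bergh's results, our theorem reaches beyond symmetric categories.

\begin{corollary}
Let $k$ be algebraically closed, and let $A$ be a finite dimensional algebra whose category of finite dimensional modules admits the structure of a finite symmetric tensor category. Then every finite dimensional algebra $A'$ which separably divides $A$ satisfies \Fg. Moreover, every finite tensor category whose underlying linear category is $\operatorname{mod}A'$ satisfies \Fgt.
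\end{corollary}

\begin{proof}
By the main theorem of \cite{Be2}, a finite tensor category with underlying category $\operatorname{mod}A$ satisfies \Fgt{} if and only if $A$ satisfies \Fg. Hence $A$ satisfies \Fg{} by Theorem \ref{thm:main}, and so does $A'$ by \cite[Corollary 3.8]{Be1}. Now apply \cite{Be2} to $A'$.
\end{proof}

Finally, write $\operatorname{Kdim}\C$ for the Krull dimension of $\Coh^*(\C)$, $\dim\operatorname{stab}\C$ for the Rouquier dimension of the stable category, and $\operatorname{repdim}\C$ for the representation dimension. The inequalities below are proved in \cite[Theorem 4.5]{Be1} under the assumption \Fgt, which we may now omit.

\begin{corollary}
Every non-semisimple finite symmetric tensor category $\C$, over any field, satisfies
$$\operatorname{Kdim}\C\le\dim\operatorname{stab}\C+1\le\operatorname{repdim}\C-1<\infty.$$
\end{corollary}

\begin{remark}
Over an algebraically closed field of characteristic zero, the first two inequalities are equalities by \cite[Theorem 4.6]{Be1}. Our methods do not decide whether this is so in positive characteristic.
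\end{remark}

\end{document}
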